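\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\def\aen{\mathfrak{a}}\def\gen{\mathfrak{g}}\def\hen{\mathfrak{h}}
\def\nen{\mathfrak{n}}\def\pen{\mathfrak{p}}\def\zen{\mathfrak{z}}
\def\Sen{\mathfrak{S}}
\def\Ac{\mathcal{A}}\def\Bc{\mathcal{B}}\def\Cc{\mathcal{C}}
\def\Ec{\mathcal{E}}\def\Fc{\mathcal{F}}\def\Kc{\mathcal{K}}
\def\Lc{\mathcal{L}}\def\Oc{\mathcal{O}}\def\Pc{\mathcal{P}}
\def\Bb{\mathbf{B}}\def\Ib{\mathbf{I}}\def\Vb{\mathbf{V}}\def\eb{\mathbf{e}}
\def\eps{\epsilon}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
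\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\AV}{AV}\DeclareMathOperator{\Ch}{SS}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Gr}{Gr}

\title[Supports and affine Lie algebras]
{Affine Lie algebras and supports of modules over symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use Harish-Chandra bimodules to split the filtration by the support on the
Grothendieck group of any symplectic reflection algebra. For wreath products we
compute the resulting grading from the basic representation of an affine Lie
algebra. This proves Etingof's conjecture for all Kleinian groups, all supports
and all parameters, with a necessary correction of its Casimir operator at some
rational parameters.
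\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and notation}

\subsection{Introduction}
The subject of this paper is the link, predicted by Etingof \cite{E}, between
symplectic reflection algebras and affine Lie algebras. Let $\Gamma\neq 1$ be a
finite subgroup of $SL_2(\CC)$, and let $H_c(\Gamma_n)$, $c=(\lambda,k)$, be
the symplectic reflection algebra of $\Gamma_n=\Sen_n\ltimes\Gamma^n$. Its
Grothendieck group is filtered by the supports of the annihilators of the
modules. Etingof's conjecture gives the dimensions of the graded pieces. One
takes the basic representation of the affine Lie algebra attached to $\Gamma$,
tensors it with a Fock space, and restricts it to a subalgebra $\aen$ which
depends on $c$.

Two parts of the conjecture are known. The first one concerns a cyclic group
$\Gamma$, for which there is a parallel statement about the category $\Oc$.
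Shan and Vasserot \cite{SV} proved it for rational $k$ under some restrictions
on $c$, which were removed in \cite[Appendix]{L4}; see \cite{GL} for irrational
$k$. The second one concerns the lowest term of the filtration: Bezrukavnikov
and Losev \cite{BL} counted the simple finite dimensional modules for every
$\Gamma$. To our knowledge the other terms were not known in general for the
binary polyhedral groups, which have no category $\Oc$. For cyclic groups,
the agreement of the filtrations on $\Oc$ and on all modules is itself a
conjecture \cite[conj.~3.3]{E}.

We prove the whole conjecture, for every $\Gamma$, $n$, $c$ and every support
(Theorem \ref{thm:main}). At some rational parameters the Casimir operator in
the formulation recalled in \cite{SV} has to be enlarged, see Remark
\ref{rk:correction}. We also prove \cite[conj.~3.3]{E} for all complex
reflection groups (Theorem \ref{thm:O}), and we observe that the Euler form is
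positive definite, as conjectured in \cite[conj.~4.1]{E}, for all symplectic
reflection algebras (Corollary \ref{cor:positive}).

The main new tool is a family of central idempotents in the Grothendieck ring
of Harish-Chandra bimodules which splits the filtration. It is modelled on the
theory of two-sided cells, compare \cite[sec.~7]{BLPW}, and it rests on Losev's
restriction functors \cite{L1}. The idempotents commute with restriction and
can be moved along hyperplanes of parameters. Adding the contributions of the
hyperplanes through $c$ gives two operators which detect the support and which
can be computed on quiver varieties. The use of Webster's functors \cite{We}
and the idea of treating one hyperplane at a time come from \cite{BL}, whose
counting theorem is an input of our proof. That Casimir operators should govern
the filtration is an insight of Bezrukavnikov and Okounkov, see \cite{E}.

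\subsection{Organisation}
Section 2 collects the facts we need on symplectic reflection algebras and on
their bimodules.

In Section 3 we construct the idempotents, for an arbitrary group, and we
compare the category of all modules with the category $\Oc$.

Section 4 deals with wreath products. Using quiver varieties, we transport the
filtration to the basic representation and show that the real root vectors of
$\aen$ preserve it.

In Section 5 we compute the operators attached to the hyperplanes.

Etingof's conjecture is stated and proved in Section 6.

\subsection{Notation}
Modules over associative algebras are finitely generated. We write $K(\Cc)$ for
the complexified Grothendieck group of an Abelian category $\Cc$, and $K(A)$,
$K(X)$ in the case of $A$-modules or of coherent sheaves on $X$. Bimodules act
on these groups by the derived tensor product. For a finite group $W$, let
$R(W)$ be the space of class functions. We set
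$\varphi(t)=\prod_{b\geqslant 1}(1-t^b)$.

\section{Reminder on symplectic reflection algebras}

\subsection{The algebra $H$ and its Grothendieck group}
Let $(V,\omega)$ be a symplectic vector space, identified with its dual, and
let $W\subset Sp(V)$ be a finite group with $V^W=0$. The algebra $H=H_c(W)$ of
\cite{EG} is the quotient of $TV\rtimes W$ by the relations
$$[u,v]=\omega(u,v)+\sum_sc_s\,\omega_s(u,v)\,s,\qquad u,v\in V.$$
Here $s$ runs over the symplectic reflections, the function $c$ is conjugation
invariant, and $\omega_s$ is the form with kernel $V^s$ which agrees with
$\omega$ on $(1-s)V$. We have $\gr H=H_0=SV\rtimes W$. So $H$ is Noetherian of
finite global dimension, and the maps $\tau\mapsto H\otimes_W\tau$ and
$M\mapsto\gr M$ identify
$$R(W)=K(H)=K(H_0).$$

An element $w$ is \emph{elliptic} if $V^w=0$. Then $\det(1-w)>0$. Let
$E(W)\subset R(W)$ be the space of functions supported on the elliptic
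elements. By the Koszul resolution, an $H_0$-module $M$ supported at $0$ has
the class $w\mapsto\tr_M(w)\det(1-w)$. These classes span $E(W)$, and their
Euler form is
\begin{equation}\label{euler}
(f,g)=|W|^{-1}\sum_{w\ \mathrm{elliptic}}f(w^{-1})\,g(w)\,\det(1-w)^{-1}.
\end{equation}

\subsection{The filtration by the support}\label{sec:support}
A \emph{parabolic subgroup} is the stabilizer of a point of $V$. The conjugacy
classes of parabolic subgroups label the symplectic leaves $\Lc$ of $V/W$. We
write $\partial\Lc=\overline\Lc\setminus\Lc$. The letter $Y$ always denotes a
closed union of leaves. For an $H$-module $M$, let $\Ch(M)\subset V/W$ be the
support of $\gr M$, and set $\AV(M)=\Ch(H/\Ann M)$. Let $F_Y\subset K(H)$ be
spanned by the classes of the modules with $\AV(M)\subset Y$.

Let $H^1$ be another such algebra, attached to $(V^1,W^1)$. Assume that $V/W$
and $V^1/W^1$ are closed subcones of one affine cone. We call an
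$(H^1,H)$-bimodule $B$ \emph{diagonal} if it has a filtration such that $\gr B$
is finitely generated and set-theoretically supported on the diagonal of this
cone. Then $B$ is finitely generated on each side.

\begin{lemma}\label{lem:diagonal}
For a diagonal bimodule $B$ we have $\AV(\Tor_a^H(B,M))\subset\AV(M)$. The
operator $[B]:R(W)\to R(W^1)$ equals $[\gr B]$. It takes $F_Y$ to $F_Y$ and
$E(W)$ to $E(W^1)$.
\end{lemma}

\begin{proof}
The spectral sequence starting from $\Tor^{H_0}(\gr B,\gr M)$ gives
$\Ch(\Tor^H_a(B,M))\subset\Ch(M)$ for all $M$. Set $I=\Ann M$ and
$T_b=\Tor^H_b(B,H/I)$. Since $T_b$ is finitely generated on the right,
$H^1/\Ann T_b$ embeds in a finite sum of copies of $T_b$. Hence
$\AV(T_b)=\Ch(T_b)\subset\AV(M)$. The first claim follows from the spectral
sequence $\Tor_a^{H/I}(T_b,M)\Rightarrow\Tor^H_{a+b}(B,M)$. The second one
holds because $\gr(B\otimes_W\tau)=(\gr B)\otimes_W\tau$. The rest follows.
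\end{proof}

We shall also use families. Let $H_\Pi$ be the filtered algebra over an affine
space $\Pi$ of parameters. The fibres of $\gr H_\Pi$ are the algebras
$H_{0,\zeta}$, whose relations have no term $\omega(u,v)$, with $\zeta$ in the
direction of $\Pi$. An $H_\Pi$-module with a good filtration has a finite
resolution by filtered modules $H_\Pi\otimes_W\tau$ which stays exact under
$\gr$. Apply this to $\Bb\otimes_W\tau$, where $\Bb$ is a $\CC[\Pi]$-linear
filtered bimodule with $\gr\Bb$ finitely generated on the left. We get that
\begin{equation}\label{constant}
\text{all derived fibres of $\Bb$ and of $\gr\Bb$ define the same operator on
$R(W)$.}
\end{equation}
The same holds for the derived fibres at $\hbar=0$ and $\hbar=1$ of a graded
bimodule over the homogenized algebras.

\subsection{Restriction of Harish-Chandra bimodules}
Let $\HC$ be the category of Harish-Chandra $H$-bimodules \cite[sec.~3]{L1}. Its
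objects are diagonal. It contains $H$ and is stable under subquotients, $\Tor$
and one-sided $\Hom$. The support of $B\in\HC$ equals $\AV(B)$, computed on
either side. Let $\HC_Y$ consist of the bimodules supported in $Y$. Their
classes span a two-sided ideal $\Kc_Y$ of the ring $\Kc=K(\HC)$.

Let $W'$ be the stabilizer of $b\in V$, let $\Lc$ be its leaf and $N$ its
normalizer. Let $V'$ be the $W'$-stable complement of $V^{W'}$, and let
$H'=H_c(W')$ be the algebra attached to $V'$. The space $E(W')$ is defined using
$V'$. A parabolic subgroup of $W'$ is parabolic in $W$. Thus a union of leaves
$Y\subset V/W$ has a preimage $Y'\subset V'/W'$. Losev \cite[thm.~1.3.1,
sec.~3]{L1} constructs a functor $B\mapsto B_\dagger$ from $\HC$ to the
Harish-Chandra $H'$-bimodules with a compatible action of $N$ extending the
adjoint action of $W'$. Let $\Bc_\Lc$ be the category of the finite dimensional
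ones. Let $U_\Lc=\bigoplus_L\End(L)$, where $L$ runs over the simple finite
dimensional $H'$-modules, which are finite in number. The following holds.
\begin{itemize}
\item[(R1)] The functor is exact, is defined in families and is linear over the
parameters. It takes $H$ to $H'$ with its obvious $N$-action. It commutes with
$\Tor$, with one-sided $\Hom$ and with the canonical maps between them.
\item[(R2)] View $\gr B$ as an equivariant sheaf on $V\times V$. Its completion
at $(b,b)$ is $W'\times W'$-equivariantly isomorphic to the completion at $0$
of the product of $\gr B_\dagger$ with the structure sheaf of the diagonal of
$V^{W'}$.
\item[(R3)] The functor identifies $\HC_{\overline\Lc}/\HC_{\partial\Lc}$ with
a full subcategory of $\Bc_\Lc$ stable under subquotients.
\item[(R4)] The support of a primitive quotient of $H$ is the closure of a
leaf. The primitive ideals with support $\overline\Lc$ correspond to the
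$N$-orbits of the modules $L$, and their intersection $I_\Lc$ satisfies
$(H/I_\Lc)_\dagger=U_\Lc$.
\end{itemize}
The last assertion of (R1) is read off from the construction, which consists of
a flat completion along $\Lc$, a Morita equivalence and the removal of a Weyl
algebra factor; see also \cite[sec.~2.4]{L5}. Since $H$ is a Jacobson ring with
finitely many primitive ideals, its prime ideals are primitive. We set
$$u_\Lc=[H/I_\Lc]\in\Kc_{\overline\Lc}.$$

\section{The grading by the support}

\subsection{The Euler form}
Let $g$ generate a finite cyclic group acting on $V$ by symplectic maps which
normalize $W$ and fix $c$. Extend each $g$-stable simple finite dimensional
$H$-module to $H\rtimes\la g\ra$. For two such modules set
$$G_g(L,L')=\sum_a(-1)^a\tr\bigl(g,\Tor^H_a(L^*,L')\bigr).$$

\begin{lemma}\label{lem:positive}
The matrix $G_g$ is Hermitian and positive definite.
\end{lemma}

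\begin{proof}
The Koszul complex $(L^*\otimes\Lambda^\bullet V\otimes L')_W$ gives
$$G_g(L,L')=|W|^{-1}\sum_{x\in Wg}\overline{\tr_L(x)}\,\tr_{L'}(x)\det(1-x).$$
So we must show that the functions $\tr_L$ are linearly independent on the
elliptic elements of $Wg$. They are independent on $Hg$ by the density theorem,
and they vanish on $[H,Hg]$. Hence it suffices to prove that $Hg/[H,Hg]$ is
spanned by the elliptic elements. For $g=1$ this is due to Konstein and Tyutin
\cite{KT}.

Choose a quaternionic Hermitian structure on $V$ invariant under $W$ and $g$.
Let $x\in Wg$, and let $s$ be a reflection with $V^x\not\subset V^s$. The
quaternionic line $(1-s)V$ is not contained in $(1-x)V$, so it meets it
trivially. Therefore $V^{sx}=V^s\cap V^x$ is smaller than $V^x$.

Now consider $Px$, where $P$ is a product of $d$ vectors. We argue by induction
on $d$, and then on $\dim V^x$. Modulo lower degree we have
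$[v,Qx]=(v-x(v))Qx$. So we may assume that $P\in S^d(V^x)$. If $x$ is elliptic
we are done. Otherwise we may assume that $P=u^d$ with $0\neq u\in V^x$. Pick
$v\in V^x$ with $\omega(v,u)=1$. Then $[v,u^{d+1}x]-(d+1)u^dx$ is a combination
of terms $P'sx$ with $P'$ of degree $d$ and $\omega_s(v,u)\neq 0$. For these
we have $V^x\not\subset V^s$, and the induction hypothesis applies.
\end{proof}

\begin{cor}\label{cor:positive}
The Euler form on the finite dimensional $H$-modules is positive definite. The
classes of the simple ones are linearly independent in $E(W)$, and so are their
$W$-characters.\qed
\end{cor}

\begin{cor}\label{cor:invertible}
The left and the right derived tensor products with $U_\Lc$ over $H'$ are
invertible operators on $K(\Bc_\Lc)$.
\end{cor}

\begin{proof}
A semisimple object of $\Bc_\Lc$ has the form
$T=\bigoplus L\otimes M_{L,L'}\otimes L'^*$. For $g\in N$ let $m_g(T)$ be the
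matrix of the traces of $g$ on the spaces $M_{L,L'}$, with $L,L'$ stable by
$g$. These matrices determine the character of $T$ as a module over
$(H'\otimes H'^{op})\rtimes N$. So they separate the elements of $K(\Bc_\Lc)$.
The left product with $U_\Lc$ replaces $m_g(T)$ by $G_g\,m_g(T)$, where $G_g$ is
the matrix for $H'$. Hence it is injective. The right product is similar.
\end{proof}

\subsection{The idempotents}
Let $\Cc$ be a Serre subcategory of the category of $H$-modules which is stable
under the functors $\Tor_a^H(B,\bullet)$, $B\in\HC$. Define
$F_YK(\Cc)\subset K(\Cc)$ as in Section \ref{sec:support}.

\begin{thm}\label{thm:idempotents}
There are orthogonal central idempotents $\eps_\Lc\in\Kc$ with sum $1$ such that,
for $\eps_Y=\sum_{\Lc\subset Y}\eps_\Lc$, the following holds.

(a) The element $\eps_Y$ is the unit of $\Kc_Y$. It is a noncommutative
polynomial without constant term in the $u_\Lc$, $\Lc\subset Y$.

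(b) We have $\eps_YK(\Cc)=F_YK(\Cc)$.

(c) Let $x\in\Kc$. If the left product with $x_\dagger$ on $K(\Bc_\Lc)$ is zero
(resp.\ invertible), then $\eps_\Lc x$ is zero (resp.\ invertible in
$\eps_\Lc\Kc$).
\end{thm}

\begin{proof}
Any ideal $I$ contains a product of prime ideals which contain $I$. Thus
$\Kc_Y=\sum_{\Lc\subset Y}\Kc_{\overline\Lc}$, and $F_YK(\Cc)$ is spanned by
the classes of modules killed by some $I_\Lc$ with $\Lc\subset Y$.

By Corollary \ref{cor:invertible} there is a polynomial $p_\Lc$ with
$p_\Lc(0)=1$ which annihilates the left product with $U_\Lc$. By (R1), (R3) and
(R4) we have
$p_\Lc(u_\Lc)\,\Kc_{\overline\Lc}\subset\Kc_{\partial\Lc}$. Define
$$1-\eps_Y=\prod_{\Lc\subset Y}p_\Lc(u_\Lc),$$
the dimension of the leaves increasing from left to right. Then $\eps_Y$ lies
in $\Kc_Y$ and is a left unit of it. In the same way there is a right unit. So
$\eps_Y$ is the unit of the ideal $\Kc_Y$, hence a central idempotent. We have
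$\Kc_{Y_1}\Kc_{Y_2}\subset\Kc_{Y_1\cap Y_2}$ and
$\Kc_{Y_1\cup Y_2}=\Kc_{Y_1}+\Kc_{Y_2}$. Thus $Y\mapsto\eps_Y$ is a lattice
homomorphism, and we get (a) with
$\eps_\Lc=\eps_{\overline\Lc}-\eps_{\partial\Lc}$.

If $x_\dagger$ acts by zero, then $x\eps_\Lc\in\Kc_{\partial\Lc}$ by (R3), so
$x\eps_\Lc=0$. If $x_\dagger$ is invertible, apply this to a polynomial in $x$
with constant term $1$. This proves (c).

In (b) the inclusion $\subset$ is clear. For the other one, by Lemma
\ref{lem:diagonal} and the formula for $1-\eps_Y$, it suffices to check that
\begin{equation}\label{lower}
p_\Lc(u_\Lc)[M]\in F_{\partial\Lc}K(\Cc)
\end{equation}
for any $M\in\Cc$ which is a module over $A=H/I_\Lc$. Call a module
\emph{small} if its variety $\AV$ lies in $\partial\Lc$. Let $T\in\HC$ be killed
by $I_\Lc$ on the right. We claim that $\Tor^A_a(T,M)$ is small for $a>0$.
Consider the canonical map of Harish-Chandra bimodules
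$$T\otimes_A\Hom_{A^{op}}(T,A)\to\End_{A^{op}}(T).$$
Since $A_\dagger=U_\Lc$ is semisimple, it becomes surjective after restriction.
So its cokernel is small. If $h$ is in the left annihilator of the cokernel,
the left multiplication by $h$ on $T$ factors through a free right $A$-module.
Hence $h$ kills $\Tor_a^A(T,M)$ for $a>0$. The claim follows.

Thus the functor $T\mapsto T\otimes_AM$ is exact modulo small modules, and it
takes small bimodules to small modules. By (R3) it defines a linear map
$$\psi:[T_\dagger]\mapsto[T\otimes_AM]\in K(\Cc)/F_{\partial\Lc}K(\Cc)$$
on the span of the classes $[T_\dagger]$ in $K(\Bc_\Lc)$. For $B\in\HC$, the
claim shows that the two spectral sequences for $B\otimes^L_HT\otimes^L_AM$
degenerate modulo small modules. They give
$\Tor^H_a(B,T)\otimes_AM\simeq\Tor_a^H(B,T\otimes_AM)$ modulo small modules. So
$\psi$ is $\Kc$-linear. It takes $[U_\Lc]$ to $[M]$, and $p_\Lc(u_\Lc)$ kills
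$[U_\Lc]$. This proves (\ref{lower}).
\end{proof}

\subsection{Restriction and elliptic classes}

\begin{prop}\label{prop:restriction}
(a) The map $\Res:R(W)\to R(W')$ satisfies $\Res\circ\,x=x_\dagger\circ\Res$
for $x\in\Kc$.

(b) Forgetting the $N$-action, we have $(\eps_Y)_\dagger=\eps_{Y'}$. For a
tensor product of two algebras we have
$\eps_{\Lc_1\times\Lc_2}=\eps_{\Lc_1}\otimes\eps_{\Lc_2}$.

(c) We have $\dim F_Y=\sum_{W'}\dim\bigl(\eps_{Y'}E(W')\bigr)^{N}$, where $W'$
runs over the conjugacy classes of parabolic subgroups.
\end{prop}

\begin{proof}
For an $H_0$-module $M$, the class $\Res[M]$ is that of the derived fibre of
$M$ at $b$. The completion of $(\gr B)\otimes_W\tau$ at $b$ is
$(\gr B)^\wedge_{(b,b)}\otimes_{W'}\tau$. So (a) follows from (R2).

For (b), note that an element $z\in\Kc_Y$ equals $\eps_Y$ as soon as, for each
$\Lc\subset Y$, it fixes the class of a quotient algebra whose restriction to
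$\Lc$ is $U_\Lc$. This is Theorem \ref{thm:idempotents}(c). The claim on tensor
products follows at once. Now take $z=(\eps_Y)_\dagger$, which is supported in
$Y'$ by (R2). Let $W''\subset W'$ be parabolic, with leaves $\Lc'\subset Y'$ and
$\Lc\subset Y$. The element $z$ fixes the class of the restriction $A$ of
$H/I_\Lc$ to $W'$. Let $A''$ be the restriction of $A$ to $W''$. By (R2), both
$A''$ and $U_\Lc$ are isomorphic, as $W''\times W''$-modules, to the generic
multiplicity of $\gr(H/I_\Lc)$ along the diagonal of $V^{W''}$. By Corollary
\ref{cor:positive} they have the same composition factors as bimodules. Since
$A''$ is a quotient algebra of $H_c(W'')$, it equals $U_\Lc=U_{\Lc'}$.

For (c), list the classes of parabolic subgroups $W_1,W_2,\dots$ by increasing
order. The functions which vanish on $W_1,\dots,W_a$ form a $\Kc$-submodule
$R_a\subset R(W)$ by (a). Each $w\in W$ is elliptic in exactly one parabolic
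subgroup, the pointwise stabilizer of $V^w$. So $\Res$ identifies
$R_{a-1}/R_a$ with the invariants of the normalizer in $E(W_a)$. Take the trace
of $\eps_Y$ and use (b).
\end{proof}

\subsection{The category $\Oc$}
Assume here that $V=V_1\oplus V_1^*$, where $V_1$ is the reflection
representation of a complex reflection group $W$. Let $\Oc$ be the category of
\cite{GGOR}. A simple object of $\Oc$ has the support $WV_1^{W'}$ in $V_1$ if
and only if its variety $\AV$ is the closure of the leaf $\Lc$ of $W'$, see
\cite{G}.

\begin{thm}\label{thm:O}
The number of simple objects of $\Oc$ with the support $WV_1^{W'}$ is
$\dim\eps_\Lc K(H)$.
\end{thm}

\begin{proof}
Grade $H$ and its Harish-Chandra bimodules by the generalized eigenvalues of
the adjoint action of the Euler element. A module lies in $\Oc$ if and only if
it admits a compatible grading and its variety $\Ch$ lies in $V_1/W$. So $\Oc$
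is stable under $\Tor_a^H(B,\bullet)$. By Theorem \ref{thm:idempotents}(b), the
number in question is the trace of $\eps_\Lc$ on $K(\Oc)$.

The $\ZZ$-graded versions of $K(\Oc)$ and $K(H)$ are free over
$\CC[t^{\pm1}]$, on the standard modules and on the modules $H\otimes_W\tau$
respectively. By the Koszul resolution, the natural map between them is the
multiplication by the function $\det(1-tw|V_1)$. It is invertible over
$\CC(t)$, and it commutes with the graded bimodules $H/I_\Lc$. So a polynomial
in the $u_\Lc$ has the same trace on both. Now set $t=1$.
\end{proof}

\section{Wreath products and the basic representation}

\subsection{The algebra $H_c(\Gamma_n)$}
Let $\Gamma\neq1$ be a finite subgroup of $SL_2(\CC)$, with irreducible
representations $\tau_0=\CC,\tau_1,\dots,\tau_r$. Let $\gen$ be the simple Lie
algebra of rank $r$ given by the McKay correspondence, $\hen$ its Cartan
subalgebra, and $\tilde\gen$ the affine Lie algebra with its scaling element.
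We use the standard symbols $\alpha_q$, $\omega_q$, $\delta$,
$\la\bullet,\bullet\ra$, with $\la\omega_0,\omega_0\ra=0$, and we identify
$\hen$ with $\hen^*$. As in \cite{E}, the relations of $H_c(\Gamma_n)$ are, for
$u,v\in\CC^2$ and $a\neq b$,
$$[u_a,v_b]=k\sum_\gamma\omega(\gamma u,v)s_{ab}\gamma_a\gamma_b^{-1},\qquad
[u_a,v_a]=\omega(u,v)\Bigl(\sum_\gamma c_\gamma\gamma_a
-k\sum_{b\neq a}\sum_\gamma s_{ab}\gamma_a\gamma_b^{-1}\Bigr),$$
where $c_1=1$. We write $c=(\lambda,k)$ with
$\lambda=|\Gamma|^{-1}\sum_{q,\gamma}c_\gamma\tr_{\tau_q}(\gamma)\,\omega_q$.
If $k\in\QQ\setminus\ZZ$, let $m$ be its denominator. Otherwise we set
$m=\infty$, and below the index $j$ and the product $mj$ are $0$.

Let $\Sigma_n$ be the $n$-th symmetric power of $\CC^2/\Gamma$. Adding the
origin gives inclusions $\Sigma_0\subset\Sigma_1\subset\cdots$, with union
$\Sigma$. Set $\Sigma_{-1}=\emptyset$. The parabolic subgroups of $\Gamma_n$
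are conjugate to the groups $\Gamma_l\times\Sen_\rho$, where $\rho$ is a
partition of $n-l$. For $a>1$, the algebra $H_k(\Sen_a)$ has one simple finite
dimensional module if $a=m$, and none otherwise \cite{BEG}. So $\eps_\Lc=0$
unless $\Lc$ is the leaf $\Lc_{i,j}$ of
$$\Gamma_l\times\Sen_m^j,\qquad n=l+i+mj.$$
As a subset of $\Sigma$, this leaf does not depend on $n$. Its dimension is
$2(i+j)$. Write $\eps_{i,j}$ for its idempotent. By Theorem
\ref{thm:idempotents}, the graded pieces of Etingof's filtration are
$$\gr_{i,j}(\Gamma_n)=F_{\overline\Lc_{i,j}}/F_{\partial\Lc_{i,j}}
=\eps_{i,j}R(\Gamma_n).$$
For a partition $\rho$, let $mj(\rho)$ be the sum of the parts divisible by $m$.

\begin{lemma}\label{lem:typeA}
The line $E(\Sen_\rho)$ is fixed by the idempotent of the leaf of
$\Sen_m^{j(\rho)}$. Further,
\begin{equation}\label{factor}
\sum_{n,i,j}\dim\gr_{i,j}(\Gamma_n)\,x^iy^jt^n=
\frac{\sum_{n,i,j}\dim\bigl(\eps_{i,j}E(\Gamma_n)\bigr)\,x^iy^jt^n}
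{\prod_{m\nmid a}(1-x^at^a)\prod_{m\mid a}(1-y^{a/m}t^a)}.
\end{equation}
\end{lemma}

\begin{proof}
The line $E(\Sen_a)$ belongs to the leaf of $\Sen_m^{j_a}$ for some $j_a$. If
$m=\infty$ then $j_a=0$. Let $m<\infty$. By Proposition \ref{prop:restriction}
and Theorem \ref{thm:O}, the simple objects of the categories $\Oc(\Sen_n)$ are
counted, according to their support, by $\prod_a(1-y^{j_a}t^a)^{-1}$. By
\cite{Wi}, those attached to $\Sen_m^j$ are labelled by a partition of $j$ and
an $m$-regular partition of $n-mj$. Comparing the two series gives $j_a=a/m$ if
$m\mid a$, and $j_a=0$ otherwise. Both claims now follow from Proposition
\ref{prop:restriction}, because the normalizer acts trivially on
$E(\Gamma_l\times\Sen_\rho)$.
\end{proof}

\subsection{The Lie algebras $\aen'$ and $\aen$}\label{sec:lie}
Let $\Vb_0$ be the basic representation of $\tilde\gen$, let $\Fc$ be the Fock
space of one boson, and set $\Vb=\Vb_0\otimes\Fc$. For $h\in\hen\oplus\CC$ we
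have operators $h(b)$ on $\Vb$ with $[h(b),h'(-b)]=b\,\la h,h'\ra$. Set
$$d(\mu)=-\la\mu,\mu\ra/2,\qquad\nu_n=\omega_0-n\delta.$$
A weight $\mu$ of $\Vb_0$ is conjugate to $\nu_{d(\mu)}$ under the affine Weyl
group $\widehat W$. The space $\bigoplus_n\Vb_0[\nu_n]$ is the polynomial
algebra on the $h(-b)$ with $h\in\hen$, $b>0$, see \cite{K}. For
$w\in\widehat W$, let $T_w$ be a Tits lift of $w$ acting on $\Vb_0$.

Let $\Delta_c$ be the set of real roots $\alpha+p\delta$, with $\alpha$ a root
of $\gen$, such that
$$\la\lambda,\alpha\ra+pk\in\ZZ.$$
Let $\Delta_c^+$ consist of the positive ones. Let $\aen'\subset\tilde\gen$ be
generated by the Cartan subalgebra and the root vectors $e_\beta$, $f_\beta$,
$\beta\in\Delta_c^+$. The $f_\beta$ generate its negative part $\nen_-$. Let
$\zen\subset\hen\oplus\CC$ be the orthogonal of the finite parts $\alpha$ of
the roots in $\Delta_c$, and let $(z_a)$ be an orthonormal basis of $\zen$. If
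$m<\infty$ we set
\begin{equation}\label{casimir}
\aen=\aen'\oplus\bigoplus_{b\neq0}\zen(mb),\qquad
\partial=\frac1m\sum_{b>0}\sum_az_a(-mb)\,z_a(mb).
\end{equation}
In this case $\zen^\perp(-mb)\subset\nen_-$ for $b>0$. If $m=\infty$ we set
$\aen=\aen'$ and $\partial=0$.

The operator $\partial$ commutes with $\aen'$ and preserves $\Vb_0\subset\Vb$.
Since $\Vb$ is unitary, it is a direct sum of simple highest weight modules
$V_\mu^{\aen'}$, and also of modules $V_\mu^\aen$. A weight $\mu$ is
\emph{dominant} if $\la\mu,\beta\ra\geqslant0$ for all $\beta\in\Delta_c^+$. We
shall use the following result, which is \cite[thm.~1.2]{BL} together with its
application to Etingof's conjecture in that paper.

\begin{thm}[Bezrukavnikov--Losev]\label{thm:BL}
The number of simple finite dimensional $H_c(\Gamma_n)$-modules is the
multiplicity of the weight $\nu_n$ in the $\aen'$-submodule of $\Vb_0$ generated
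by the spaces $\Vb_0[\mu]$ with $d(\mu)=0$.
\end{thm}

\subsection{Reminder on quiver varieties}
Let $\pen=\CC^{r+1}$ be the space of linear forms on the root lattice. Let
$\mu=\omega_0-\sum v_q\alpha_q$ be a weight of $\Vb_0$. For $\zeta\in\pen$ and a
generic stability condition $\theta$, let $X_\zeta^\theta(\mu)$ be the quiver
variety of the McKay quiver with the dimension vector $v$ and a one dimensional
framing at the vertex $0$. We omit $\zeta$ if it is zero, and $\theta$ if all
$\theta_q$ are positive. This variety is smooth, connected, of dimension
$2d(\mu)$, and semismall over its affinization. Let $Z_\zeta(\mu)$ be the fibre
square of $X_\zeta(\mu)$ over the affinization. We need the following facts
\cite{N1}, \cite{N2}, \cite{M}, see also \cite[sec.~2.1]{BL}.
\begin{itemize}
\item[(Q1)] The cohomology of $X^\theta_\zeta(\mu)$ is canonically independent
of $(\theta,\zeta)$ and vanishes above the degree $2d(\mu)$. In that degree the
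intersection form is nondegenerate, and both homology and cohomology are
identified with $\Vb_0[\mu]$. The intersection form is a multiple of the
contravariant form. The operators $e_q$, $f_q$ are given, up to signs depending
only on the weight, by the Hecke correspondences, which exist whenever
$\zeta(\alpha_q)=0$.
\item[(Q2)] There are reflection isomorphisms
$X_\zeta^\theta(\mu)\simeq X_{w\zeta}^{w\theta}(w\mu)$, $w\in\widehat W$. The
semisimplification maps $X^\theta(\mu)\to\Sigma$ commute with them and with the
Hecke correspondences. The variety $X^\theta(\nu_n)$ is a resolution of
$\Sigma_n$.
\end{itemize}
By the Riemann-Roch theorem \cite[sec.~5.11]{CG}, the Chern character turns the
convolution with a coherent sheaf on $Z_\zeta(\mu)$ into the convolution with
its cycle of dimension $2d(\mu)$, plus terms which raise the codimension. So the
sheaf acts on $\Vb_0[\mu]$ through its cycle, and a class with zero cycle acts
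nilpotently on $K(X_\zeta(\mu))$. The first assertion also holds on the fibre
product of two different quiver varieties.

\begin{lemma}\label{lem:wall}
(a) The reflection isomorphism for $w$ acts on $\Vb_0[\mu]$ as $\pm T_w$.

(b) Let $\beta$ be a positive real root, and let $\zeta$ be generic with
$\zeta(\beta)=0$. A cycle on $Z_\zeta(\nu_n)$ in which the diagonal has
coefficient $0$ acts on $\Vb_0[\nu_n]$ as a polynomial in $f_\beta e_\beta$
without constant term.
\end{lemma}

\begin{proof}
Let $p=\la\mu,\alpha_q\ra\geqslant0$, and let $\zeta$ be generic with
$\zeta(\alpha_q)=0$. The only unframed simple module is the one at the vertex
$q$. So the affinization of $X_\zeta(\mu)$ is stratified by open subsets of the
connected varieties $X_\zeta(\mu+s\alpha_q)$, $0\leqslant s\leqslant S$, where
$S$ is maximal such that $\mu+S\alpha_q$ is a weight. Over the $s$-th stratum,
the fibre is $\Gr(s,p+2s)$ and the transversal slice is its cotangent bundle
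\cite{N2}. Hence $Z_\zeta(\mu)$ has one irreducible component for each stratum.

Part (a) is known, compare \cite{BL}; here is a verification for the simple
reflection $s_q$. The reflection acts through the specialization at $\zeta$ of
its graph, and $T_{s_q}$ is a polynomial in $e_q$, $f_q$. So both are given by
cycles on the fibre product of $X_\zeta(s_q\mu)$ and $X_\zeta(\mu)$. By
triangularity, such a cycle is determined by its effect on the classes of the
fibres, which is computed in the slices. The reflection reverses the complex
structure of the zero section, so it gives the sign $(-1)^{s(p+s)}$. The Hecke
correspondence takes $[\Gr(a,p+2s)]$ to $(-1)^a(a+1)[\Gr(a+1,p+2s)]$. On the
vectors of weight $p$ in the $\mathfrak{sl}_2$-module of highest weight $p+2s$
we have $T_{s_q}=\pm(-1)^s\frac{s!}{(p+s)!}f_q^p$. Thus $T_{s_q}$ gives the
sign $\pm(-1)^{s+ps}$, where $\pm$ does not depend on $s$. This proves (a).

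For (b), choose $w$ with $w\beta=\alpha_q$ and set $\mu=w\nu_n$. By (a) we may
work on $Z_\zeta(\mu)$. The cycles without diagonal form an algebra of dimension
at most $S$, which contains $f_qe_q$. The dimension of $\Vb_0[\mu+s\alpha_q]$ is
the number of $r$-partitions of $d(\mu)-s(p+s)$. It decreases strictly for
$1\leqslant s\leqslant S+1$. So $f_qe_q$ has $S$ distinct nonzero eigenvalues
on $\Vb_0[\mu]$, and its powers span this algebra.
\end{proof}

\subsection{Reminder on quantization}
For $\chi\in\pen$, quantum Hamiltonian reduction gives a
$\CC^\times$-equivariant sheaf of $\CC[[\hbar]]$-algebras
$\Ac^\theta_\chi(\mu)$ on $X^\theta(\mu)$. We normalize $\chi$ as in \cite{BL}.
Write $\chi\equiv\chi'$ if $\chi-\chi'\in\ZZ^{r+1}$. A \emph{kernel} is an
equivariant, complete, $\hbar$-flat bimodule $\Ec$ over two such sheaves, such
that $\Ec_0=\Ec/\hbar\Ec$ is coherent and supported on the fibre product over
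$\Sigma$.
\begin{itemize}
\item[(Q3)] The reflection isomorphisms lift to
$\Ac_\chi^\theta(\mu)\simeq\Ac^{w\theta}_{\chi'}(w\mu)$ with $\chi'\equiv w\chi$.
If $\chi\equiv\chi'$, a line bundle on the diagonal lifts to a kernel between
$\Ac^\theta_\chi(\mu)$ and $\Ac^\theta_{\chi'}(\mu)$. See \cite[sec.~2, 3]{BL}.
\item[(Q4)] If $\chi(\alpha_q)\in\ZZ$, a line bundle on the Hecke correspondence
lifts to a kernel between $\Ac_\chi(\mu)$ and $\Ac_{\chi'}(\mu\pm\alpha_q)$ for
some $\chi'\equiv\chi$. See \cite{We} and \cite[sec.~5]{BL}. (Take $q$ to be a
source. The reduction by $GL(v_q)$ gives differential operators on a line bundle
over the product of a Grassmannian and a vector space. The kernel is the
reduction, by the remaining group, of the $\delta$-module of the incidence
variety.)
\item[(Q5)] There is a Procesi bundle $\Pc$ on $X^\theta(\nu_n)$, that is, a
tilting bundle with $\End(\Pc)=H_0$ and $\Pc^{\Gamma_n}$ trivial \cite{BK}. It
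deforms to the varieties $X_\zeta^\theta(\nu_n)$, where it gives derived
equivalences with the algebras $H_{0,\zeta}$, and to the quantizations, in a
family over $\pen$. It can be chosen so that its endomorphism algebra over
$\Ac^\theta_\chi(\nu_n)$ is the homogenization of $H_c(\Gamma_n)$, where
$\chi-\lambda-k\omega_0$ is a constant element of $\ZZ^{r+1}$. The spherical
subalgebra is the algebra of global sections of the quantization, which does not
depend on $\theta$. See \cite{EGGO}, \cite[sec.~6]{L2},
\cite[thm.~1.1, sec.~2]{L3}.
\end{itemize}
Note that $\Delta_c$ is the set of real roots $\beta$ with $\chi(\beta)\in\ZZ$.
By (Q5) we have $R(\Gamma_n)=K(X^\theta_\zeta(\nu_n))$, and the Chern character
does not depend on $\zeta$. For $\zeta=0$, the subspace $E(\Gamma_n)$ is spanned
by the sheaves supported on the fibre over $0\in\Sigma_n$. The Chern character
of such a sheaf is dual to its cycle, and the Euler form is $(-1)^n$ times the
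intersection form. Both forms are nondegenerate. So the Chern character is an
isomorphism
$$\kappa:E(\Gamma_n)\to\Vb_0[\nu_n]$$
which takes (\ref{euler}) to a multiple of the contravariant form.

\subsection{The action of $\aen'$ on the filtration}
Fix $\chi$ and a weight $\mu$, and set $d=d(\mu)$. A \emph{model} is a pair
$(\theta,w)$ with $w\mu=\nu_d$. By (Q3) and (Q5), it gives a Procesi bundle on
$X^\theta(\mu)$, an algebra $H_{c'}(\Gamma_d)$ with $\Delta_{c'}=w\Delta_c$, and
an isomorphism $E(\Gamma_d)\to\Vb_0[\mu]$. For $Y\subset\Sigma$, let
$F_Y\Vb_0[\mu]$ be the image of $E(\Gamma_d)\cap F_Y=\eps_YE(\Gamma_d)$, where
$Y$ stands for $Y\cap\Sigma_d$.

\begin{lemma}\label{lem:kernel}
For any choice of models, the convolution with the cycle of a kernel takes
$F_Y\Vb_0[\mu]$ to $F_Y\Vb_0[\mu']$.
\end{lemma}

\begin{proof}
Tensor the kernel with the quantized Procesi bundle on one side and with the
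dual one on the other side, and call the result $\Ec$. The bimodules
$H^a(\Ec_0)$ are graded, finitely generated and supported on the diagonal of
$\Sigma$. Their degrees are bounded below. So the inverse system
$H^a(\Ec/\hbar^p\Ec)$ stabilizes in each degree. Its graded limit $\Bb^a$ is a
bimodule over the homogenized algebras, and we have exact sequences
$$\Bb^a\xrightarrow{\hbar}\Bb^a\to H^a(\Ec_0)\to\Bb^{a+1}
\xrightarrow{\hbar}\Bb^{a+1}.$$
Hence $\Bb^a$ is finitely generated and $B^a=\Bb^a/(\hbar-1)$ is diagonal. By
(\ref{constant}), the operator $\sum(-1)^a[B^a]$ equals
$\sum(-1)^a[H^a(\Ec_0)]$, which is the convolution with the classical limit of
the kernel. Now apply Lemma \ref{lem:diagonal}.
\end{proof}

\begin{prop}\label{prop:submodule}
The space $F_Y\Vb_0[\mu]$ does not depend on the model. The sum
$F_Y\Vb_0=\bigoplus_\mu F_Y\Vb_0[\mu]$ is an $\aen'$-submodule of $\Vb_0$.
\end{prop}

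\begin{proof}
By Lemma \ref{lem:kernel} and (Q3), the space does not depend on $w$, and it
depends on $\chi$ only modulo $\ZZ^{r+1}$. To change $\theta$, we may assume
that $\mu=\nu_d$ and $w=1$. Two stability conditions give two families $H^1$,
$H^2$ over $\pen$ with the same spherical subalgebra
$A=\eb H^1\eb=\eb H^2\eb$, where $\eb$ is the averaging idempotent. Set
$\Bb=H^2\eb\otimes_A\eb H^1$. Its derived fibres have diagonal homology, so its
operator preserves the filtrations. By (\ref{constant}) this operator can be
computed from $\gr\Bb$ at a generic $\zeta$. There the two quiver varieties are
the same affine variety, and the equivalences in (Q5) are $M\mapsto\eb M$. Since
$\eb(\gr\Bb)\eb=\gr A$, the operator is the identity of the Grothendieck group
of this variety. This proves the first claim.

By Lemma \ref{lem:wall}(a), the operator $T_w$ takes the filtration for $\chi$
to the filtration for $w\chi$. Let $\beta\in\Delta_c$ and $w\beta=\alpha_q$.
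Then $(w\chi)(\alpha_q)\in\ZZ$. So $e_q$, $f_q$ preserve the filtration for
$w\chi$ by (Q4) and Lemma \ref{lem:kernel}. Hence $e_\beta$, $f_\beta$ preserve
the filtration for $\chi$.
\end{proof}

\begin{cor}\label{cor:finite}
For $l>0$, the map $\kappa$ takes the classes of the finite dimensional
$H_c(\Gamma_l)$-modules into $\nen_-\Vb_0$.
\end{cor}

\begin{proof}
The submodule $F_{\Sigma_0}\Vb_0$ contains the one in Theorem \ref{thm:BL}.
By that theorem they agree in the weight $\nu_l$. The latter submodule is
generated by highest weight vectors of weights $\mu$ with $d(\mu)=0$, while
$d(\nu_l)>0$.
\end{proof}

\section{The operators attached to the hyperplanes}

From now on we identify $E(\Gamma_n)$ with $\Vb_0[\nu_n]$ via $\kappa$, for a
positive $\theta$. We write $\Kc(c)$, $\eps_Y(c)$ and so on when the parameter
varies.

\subsection{Moving the idempotents}\label{sec:moving}
Let $\Pi$ be an affine hyperplane of parameters $(\lambda,k)$ defined over
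$\QQ$. Call $c'\in\Pi$ \emph{generic} if it lies on no proper subvariety of
$\Pi$ defined over $\overline\QQ$. The generic points are Zariski dense, and
they are conjugate under the automorphisms of $\CC$ over $\overline\QQ$. The
ideal $I_\Lc(c')$ is stable under the automorphisms which fix $c'$. So it is
defined over the field $\overline\QQ(c')=\overline\QQ(\Pi)$. Intersect it with
the algebra over $\overline\QQ[\Pi]$ and extend the scalars to $\CC$. We get an
ideal $\Ib_\Lc\subset H_\Pi$ such that $H_\Pi/\Ib_\Lc$ is torsion free over
$\CC[\Pi]$, with the derived fibre $H/I_\Lc$ at every generic point.

By (R1) the restrictions of $H_\Pi/\Ib_\Lc$ are torsion free. By generic
freeness, those to the leaves outside $\overline\Lc$ are zero. So for any
$c\in\Pi$ the derived fibre of $H_\Pi/\Ib_\Lc$ defines a class
$u^\Pi_\Lc(c)\in\Kc_{\overline\Lc}(c)$. Write $\eps_Y(c')$ as a polynomial as in
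Theorem \ref{thm:idempotents}(a), and substitute these classes. We get
$$\eps_Y^\Pi(c)\in\Kc_Y(c).$$
By (\ref{constant}), the operators $u_\Lc^\Pi$ and $\eps^\Pi_Y$ on
$R(\Gamma_n)$ do not depend on $c$. Further, they are convolutions with classes
on $Z_\zeta(\nu_n)$ for any $\zeta$ in the direction of $\Pi$, because the
centre of $\gr H_\Pi$ acts in the same way on both sides of
$\gr(H_\Pi/\Ib_\Lc)$.

\subsection{The real roots}
Fix $c$. For $\beta=\alpha+p\delta\in\Delta_c^+$, let $\Pi(\beta)$ be the
hyperplane through $c$ on which $\la\lambda,\alpha\ra+pk$ is constant. Its
direction is $\{\zeta\,;\,\zeta(\beta)=0\}$. Set
$\pi_\beta=\eps^{\Pi(\beta)}_{\Sigma_{n-1}}$.

\begin{lemma}\label{lem:projector}
The operator $\pi_\beta$ acts on $\Vb_0[\nu_n]$ as the orthogonal projector onto
$f_\beta\Vb_0[\nu_n+\beta]$.
\end{lemma}

\begin{proof}
At a generic point of $\Pi(\beta)$, the operator $\pi_\beta$ is a projector onto
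$F_{\Sigma_{n-1}}$. The classes in this space have rank zero. So the diagonal
has coefficient $0$ in the cycle of $\pi_\beta$. By Lemma \ref{lem:wall}(b),
$\pi_\beta$ is a polynomial in $f_\beta e_\beta$ without constant term. Thus it
is an orthogonal projector onto a subspace of $f_\beta\Vb_0[\nu_n+\beta]$. On
the other hand $d(\nu_n+\beta)=n-p-1$. So this whole space lies in
$F_{\Sigma_{n-1}}\Vb_0$ by Proposition \ref{prop:submodule}.
\end{proof}

\begin{prop}\label{prop:real}
For a dominant weight $\mu$ we have
$F_{\Sigma_{d(\mu)-1}}\Vb_0[\mu]=(\nen_-\Vb_0)[\mu]$.
\end{prop}

\begin{proof}
The right hand side is the sum of the spaces
$\tilde\gen_{-\beta}\Vb_0[\mu+\beta]$ over all $\beta\in\Delta_c$ with
$\la\mu,\beta\ra\geqslant0$. This description is compatible with the operators
$T_w$. So, changing $c$, we may assume that $\mu=\nu_n$. Set
$$C=\sum_\beta\pi_\beta(c)\in\Kc_{\Sigma_{n-1}}(c),$$
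the sum being over the roots $\alpha+p\delta\in\Delta_c^+$ with $p\leqslant n$.
By Lemma \ref{lem:projector}, the element $C$ acts on $\Vb_0[\nu_n]$ as a
positive semidefinite operator with the image $(\nen_-\Vb_0)[\nu_n]$. Hence it
suffices to prove that $C$ is invertible in $\Kc_{\Sigma_{n-1}}$. By Theorem
\ref{thm:idempotents}(c), we must check that $C_\dagger$ is invertible on
$K(\Bc_\Lc)$ for the leaf $\Lc$ of $W'=\Gamma_l\times\Sen_m^j$ with $l>0$.

Let $\Pi=\Pi(\beta)$, and let $\Ib$ be one of the ideals of Section
\ref{sec:moving}. The function $k$ is not constant on $\Pi$. So
$H_\Pi(\Sen_m^j)$ becomes central simple over $\CC(\Pi)$. Since
$(H_\Pi/\Ib)_\dagger$ is torsion free, we get
$$(H_\Pi/\Ib)_\dagger=\bigl(H_\Pi(\Gamma_l)/\Ib'\bigr)
\otimes_{\CC[\Pi]}H_\Pi(\Sen_m^j)$$
for some ideal $\Ib'$. We have $N=\Gamma_l\times N''$ with
$N''\subset\Gamma_{n-l}$, and $N''$ acts trivially on the first factor by (R1).
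Therefore $\pi_\beta(c)_\dagger=\pi'_\beta(c)\otimes1$ as an equivariant class,
where $\pi'_\beta(c)$ is a polynomial in the derived fibres of the algebras
$H_\Pi(\Gamma_l)/\Ib'$. At a generic point, $\pi'_\beta$ acts on $R(\Gamma_l)$
as $\eps_{\Sigma_{l-1}}$ by Proposition \ref{prop:restriction}(b). So, by
(\ref{constant}) and Lemma \ref{lem:projector}, the element $\pi_\beta'(c)$ acts
on $\Vb_0[\nu_l]$ as the orthogonal projector onto
$f_\beta\Vb_0[\nu_l+\beta]$.

Thus $C'=\sum_\beta\pi'_\beta(c)$ is invertible on $(\nen_-\Vb_0)[\nu_l]$. By
Corollaries \ref{cor:positive} and \ref{cor:finite}, it is invertible on the
Grothendieck group of the finite dimensional $H_c(\Gamma_l)$-modules. This group
is a tensor factor of $K(\Bc_\Lc)$, and $C_\dagger=C'\otimes1$ acts through it.
\end{proof}

\begin{cor}\label{cor:real}
The module $F_{\Sigma_a}\Vb_0$ is the sum of the $\aen'$-isotypic components of
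$\Vb_0$ whose highest weight $\mu$ satisfies $d(\mu)\leqslant a$.
\end{cor}

\begin{proof}
It is a submodule which contains $\Vb_0[\mu]$ if $d(\mu)\leqslant a$. By
Proposition \ref{prop:real} it has no highest weight vector of weight $\mu$ if
$d(\mu)>a$.
\end{proof}

\subsection{The imaginary roots}
For a partition $\rho$ of $n$, let $E_\rho\subset E(\Gamma_n)$ consist of the
functions supported on the elements whose image in $\Sen_n$ has the cycle type
$\rho$. Let $J$ be the operator on $E(\Gamma_n)$ which acts on $E_\rho$ by
$j(\rho)$.

\begin{prop}\label{prop:imaginary}
The operator $J$ commutes with the idempotents $\eps_{i,j}(c)$. It acts by $j$
on $\eps_{n-mj,j}(c)E(\Gamma_n)$.
\end{prop}

\begin{proof}
We may assume that $m<\infty$. Let $\Pi$ be the hyperplane through $c$ on which
$k$ is constant. Write $\Lc_j=\Lc_{n-mj,j}$ and $Y_j=\overline\Lc_j$, and set
$\tilde J=\sum_{j\geqslant1}\eps^\Pi_{Y_j}$. This operator comes from $\Kc(c)$,
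so it commutes with the idempotents.

The algebra $H'=H_k(\Sen_m^j)$ is constant along $\Pi$. The restriction of
$H_\Pi/\Ib_{\Lc_j}$ to $\Lc_j$ is a torsion free quotient of
$\CC[\Pi]\otimes H'$ whose generic fibres are all equal to $U_{\Lc_j}$. So it is
$\CC[\Pi]\otimes U_{\Lc_j}$. By Theorem \ref{thm:idempotents}(c), the image of
$u^\Pi_{\Lc_j}$ contains $\eps_{\Lc_j}(c)R(\Gamma_n)$. For $j'\leqslant j$ we
have $\eps^\Pi_{Y_{j'}}u_{\Lc_j}^\Pi=u_{\Lc_j}^\Pi$ as operators, since this
holds at a generic point. For $j'>j$ we have
$\eps_{Y_{j'}}^\Pi(c)\,\eps_{\Lc_j}(c)=0$, since the first factor lies in
$\Kc_{Y_{j'}}$. Hence $\tilde J$ acts by $j$ on $\eps_{\Lc_j}(c)R(\Gamma_n)$.

It remains to see that $\tilde J=J$ on $E(\Gamma_n)$. Let $\zeta$ be generic
with $\zeta(\delta)=0$. Then $X_\zeta(\nu_n)$ is the Hilbert scheme of $n$
points on a smooth affine surface \cite{Ku}. So $Z_\zeta(\nu_n)$ has one
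irreducible component for each partition of $n$. We have also
$H_{0,\zeta}(\Gamma_n)=H_{0,\zeta}(\Gamma)^{\otimes n}\rtimes\Sen_n$. Tensoring
modules with a representation of $\Sen_n$ is linear over the centre. Thus, for
$\phi\in R(\Sen_n)$, the multiplication $x_\phi$ by $\phi$ on $R(\Gamma_n)$ is
the convolution with a class on $Z_\zeta(\nu_n)$. If its cycle is zero, then
$x_\phi$ is nilpotent, so $\phi=0$. By dimension, every cycle is the cycle of
some $x_\phi$.

Choose $\phi$ so that $x_\phi$ and $\tilde J$ have the same cycle. Then
$\tilde J-x_\phi$ is zero on $E(\Gamma_n)$ and nilpotent on $R(\Gamma_n)$. Both
operators preserve the flag $(R_a)$ in the proof of Proposition
\ref{prop:restriction}. On the subquotient $E(\Sen_\rho)$ they act by
$j(\rho)$, see Lemma \ref{lem:typeA}, and by $\phi(\rho)$. So
$\phi(\rho)=j(\rho)$.
\end{proof}

\subsection{Comparison of two Fock spaces}
The induction makes $\bigoplus_nE(\Gamma_n)$ the polynomial algebra on elements
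$p_b(f)$, $b>0$, which are linear in $f\in E(\Gamma)$. Here $p_b(f)$ takes the
value $bf(\gamma)$ on the $b$-cycles with the cycle product $\gamma$, and $0$
elsewhere. Identify $\hen$ with $E(\Gamma)$ by the isometry
$\alpha_q\mapsto\tr_{\tau_q}(\gamma)\det(1-\gamma)$. Then (\ref{euler}) is the
Fock form with $(p_b(h),p_b(h'))=b\,\la h,h'\ra$, and $E_\rho$ is spanned by
the monomials $\prod_ap_{\rho_a}(h_a)$. Let $\Vb_{0,\rho}\subset\Vb_0[\nu_n]$ be
spanned by the monomials $\prod_ah_a(-\rho_a)$. A geometric statement close to
the next lemma is proved for type $A$ in \cite{Ng}. We deduce ours from the case
$k=0$.

\begin{lemma}\label{lem:fock}
If $r\geqslant2$ then $\kappa(E_\rho)=\Vb_{0,\rho}$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a positive root of $\gen$. The splitting
$\hen=\CC\alpha\oplus\alpha^\perp$ decomposes each Fock space as a tensor
product. Let $D_\alpha$ be the degree in the first factor. Take $k=0$, and take
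$\lambda$ generic with $\la\lambda,\alpha\ra=0$. Then
$\Delta_c=\pm\alpha+\ZZ\delta$. The vectors of the second factor are highest
weight vectors for $\aen'$, and $\alpha(-b)\in\aen'$. By Corollary
\ref{cor:real}, the space $F_{\Sigma_{n-l}}\Vb_0[\nu_n]$ is the sum of the
eigenspaces of $D_\alpha$ with the eigenvalues $\geqslant l$.

On the other hand $H_c(\Gamma_n)=H_c(\Gamma)^{\otimes n}\rtimes\Sen_n$, and
$H_c(\Gamma)$ has a finite dimensional module $M$ of class $\alpha$, see
\cite{CBH}. The classes of the modules $M^{\otimes l}\otimes\sigma$, with
$\sigma$ a representation of $\Sen_l$, span the part of degree $l$ of
$\CC[p_1(\alpha),p_2(\alpha),\dots]$. The module induced from such a module and
from any $H_c(\Gamma_{n-l})$-module has its variety $\AV$ in $\Sigma_{n-l}$.
So $E(\Gamma_n)\cap F_{\Sigma_{n-l}}$ contains the eigenspaces of $D_\alpha$
with the eigenvalues $\geqslant l$. It is their sum, by dimension. The operators
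$D_\alpha$ are self-adjoint and $\kappa$ is an isometry up to a scalar. Hence
$\kappa$, which does not depend on $c$, commutes with all $D_\alpha$.

Let $\mathfrak{gl}(\hen)[u]$ act on both Fock spaces by derivations, $A(u)$
acting as $A(b)$ on the generators of degree $b$. Then $D_\alpha=uP_\alpha$,
where $P_\alpha$ is the orthogonal projector onto $\CC\alpha$. The $P_\alpha$
span the symmetric matrices. Since $r\geqslant2$, the Lie algebra generated by
the $uP_\alpha$ contains $u^{2a}A$ for $A$ skew-symmetric and $u^{2a+1}A$ for
$A$ symmetric of trace zero, for all $a\geqslant1$. By Vandermonde, its
evaluation at $u=1,\dots,n$ contains $\mathfrak{sl}(\hen)^n$. If $\rho$ has
$n_b$ parts equal to $b$, then $E_\rho$ and $\Vb_{0,\rho}$ are isomorphic to
$\bigotimes_bS^{n_b}\hen$. These modules are simple and pairwise
non-isomorphic. The lemma follows.
\end{proof}

\begin{prop}\label{prop:top}
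The dimension of $\eps_{n-mj,j}E(\Gamma_n)$ is the multiplicity of the
eigenvalue $j$ of $\partial$ on $(\Vb_0/\nen_-\Vb_0)[\nu_n]$.
\end{prop}

\begin{proof}
By Propositions \ref{prop:real} and \ref{prop:imaginary}, this dimension is the
multiplicity of the eigenvalue $j$ of $J$ on the same quotient. So we may assume
that $m<\infty$. Let $J_0$ be defined as $\partial$ in (\ref{casimir}), with
$\hen$ in place of $\zen$. It acts on $\Vb_{0,\rho}$ by $j(\rho)$. It agrees
with $\partial$ on $\Vb_0/\nen_-\Vb_0$, because $\zen^\perp(-mb)\subset\nen_-$.
If $r\geqslant2$ then $J=J_0$ by Lemma \ref{lem:fock}, and we are done. If
$\Delta_c$ is empty, it suffices to note that $\dim E_\rho=\dim\Vb_{0,\rho}$.

There remains the case where $r=1$ and $\Delta_c^+$ has the simple roots
$\alpha+p\delta$ and $-\alpha+(m-p)\delta$, with $0\leqslant p<m$. Then
$\partial=0$ on $\Vb_0$. So we must check that $\eps_{n,0}E(\Gamma_n)$ has the
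dimension of the whole quotient. Let $\varrho$ be a Weyl vector of $\aen'$, and
let $w$ run over the Weyl group of $\aen'$. Set $\eta_w=\varrho-w\varrho$. Then
$d(\nu_n+\eta_w)=n-\la\omega_0+\varrho,\eta_w\ra$. The Weyl-Kac formula gives
$$\sum_n\dim(\Vb_0/\nen_-\Vb_0)[\nu_n]\,t^n
=\sum_{n,w}(-1)^w\dim\Vb_0[\nu_n+\eta_w]\,t^n=\Theta(t)/\varphi(t),$$
$$\Theta(t)=\prod_{b\geqslant1}(1-t^{(m+2)b})(1-t^{(m+2)b-p-1})
(1-t^{(m+2)(b-1)+p+1}).$$
By Theorem \ref{thm:O} and \cite{GGOR}, the integer $\dim\gr_{n,0}(\Gamma_n)$ is
the number of simple modules of the Hecke algebra of type $B_n$ with the
parameter $\xi=\exp(2\pi\sqrt{-1}\,k)$, the ratio of the two cyclotomic
parameters being $\xi^{\pm p}$. By \cite{AM}, the generating series of these
numbers is the principal character of the simple $\widehat{\mathfrak{sl}}_m$-module
with the highest weight $\omega_0+\omega_p$. In the product formula
\cite[prop.~10.10]{K} for this character, the numerator is
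$\varphi(t)^{m-2}\Theta(t)$ and the denominator is $\varphi(t)^m/\varphi(t^m)$.
So the series is $\Theta(t)\varphi(t^m)/\varphi(t)^2$. Now (\ref{factor}) yields
$\sum_n\dim(\eps_{n,0}E(\Gamma_n))\,t^n=\Theta(t)/\varphi(t)$, as required.
\end{proof}

\section{The filtration of the basic representation and Etingof's conjecture}

\subsection{Etingof's conjecture}
Let $V^\aen_\mu[\nu,j]$ be the subspace of $V_\mu^\aen$ of weight $\nu$ on which
the operator $\partial$ of Section \ref{sec:lie} acts by $j$.

\begin{thm}\label{thm:main}
For every finite subgroup $\Gamma\neq1$ of $SL_2(\CC)$, every parameter
$c=(\lambda,k)$ and all $n,i,j$, we have
\begin{equation}\label{main}
\dim\gr_{i,j}(\Gamma_n)=\sum_\mu\dim V^\aen_\mu[\omega_0-n\delta,j]\cdot
\dim\Hom_\aen(V_\mu^\aen,\Vb),
\end{equation}
where $\mu$ runs over the dominant weights with $\la\mu,\mu\ra=-2i$. If $\Gamma$
is cyclic, this is also the number of simple objects of $\Oc$ whose support is
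the one attached to $\Gamma_{n-i-mj}\times\Sen_m^j$.
\end{thm}

Recall that $j=0$ if $k$ is irrational or an integer. In all cases, the $s$-th
graded piece of the filtration by $\frac12\dim\AV$ is
$\bigoplus_{i+j=s}\gr_{i,j}(\Gamma_n)$.

\begin{rk}\label{rk:correction}
Let $m<\infty$. For a cyclic group, $\aen$ is the Lie algebra in
\cite[sec.~6.3]{SV}. The Casimir operator there is built from the summand $\CC$
of $\hen\oplus\CC$ alone. It equals $\partial$ when $\zen=\CC$, which holds for
all the parameters treated in \cite{SV}. In general it cannot replace
$\partial$. Indeed, let $\Delta_c=\emptyset$, $n=m$ and $i=j=0$. With the
smaller operator, the right hand side of (\ref{main}) would be
$\dim\hen(-m)=r$, while there is no finite dimensional module by Theorem
\ref{thm:BL}.
\end{rk}

\subsection{Proof of the theorem}
Let $\Vb^{i,j}$ be the $\aen'$-submodule of $\Vb$ generated by the highest
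weight vectors of weights $\mu$ with $d(\mu)=i+mj$ on which $\partial$ acts by
$j$. Define $\Vb_0^{i,j}\subset\Vb_0$ in the same way. If $m<\infty$, the module
$V_\mu^\aen$ is the tensor product of $V_\mu^{\aen'}$ with the polynomial
algebra on the spaces $\zen(-mb)$. Its $j$-th eigenspace for $\partial$ is a sum
of copies of $V^{\aen'}_{\mu-mj\delta}$, and $d(\mu-mj\delta)=d(\mu)+mj$. So the
right hand side of (\ref{main}) is $\dim\Vb^{i,j}[\nu_n]$. This is clear also if
$m=\infty$.

The generator of degree $a$ of $\Fc$ commutes with the root vectors of $\aen'$
and adds $a$ to $d(\mu)$. It adds $a/m$ to the eigenvalue of $\partial$ if
$m\mid a$, and $0$ otherwise. So the generating series of the spaces
$\Vb^{i,j}[\nu_n]$ and $\Vb_0^{i,j}[\nu_n]$ differ by the denominator in
(\ref{factor}). We are reduced to proving that
\begin{equation}\label{elliptic}
\dim\eps_{i,j}E(\Gamma_n)=\dim\Vb_0^{i,j}[\nu_n].
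\end{equation}

Set $d=i+mj$. By Proposition \ref{prop:submodule}, the quotient
$$G=F_{\overline\Lc_{i,j}}\Vb_0\big/F_{\partial\Lc_{i,j}}\Vb_0$$
is a semisimple $\aen'$-module, and the left hand side of (\ref{elliptic}) is
$\dim G[\nu_n]$. Since $\Lc_{i,j}\subset\Sigma_d$, the highest weights $\mu$ of
$G$ satisfy $d(\mu)\leqslant d$ by Corollary \ref{cor:real}. Since $\Lc_{i,j}$
does not meet $\Sigma_{d-1}$, all weights $\mu$ of $G$ satisfy
$d(\mu)\geqslant d$. So the highest weights have $d(\mu)=d$.

Let $\mu$ be dominant with $d(\mu)=d$. For $\beta\in\Delta_c^+$ we have
$d(\mu+\beta)=d-\la\mu,\beta\ra-1<d$. Thus $e_\beta$ kills $G[\mu]$, and the
multiplicity of $V_\mu^{\aen'}$ in $G$ is $\dim G[\mu]$. Choose a model
$(\theta,w)$ for $\mu$, with the parameter $c'$. Then
$\dim G[\mu]=\dim\eps_{i,j}(c')E(\Gamma_d)$. The operator $T_w$ intertwines the
filtrations and the operators $\partial$ attached to $c$ and $c'$. So, by
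Propositions \ref{prop:real} and \ref{prop:top}, this dimension is the
multiplicity of the eigenvalue $j$ of $\partial$ on
$$\Vb_0[\mu]\big/F_{\Sigma_{d-1}}\Vb_0[\mu]=(\Vb_0/\nen_-\Vb_0)[\mu].$$
The latter is the multiplicity of $V_\mu^{\aen'}$ in $\Vb_0^{i,j}$. Hence
$G\simeq\Vb_0^{i,j}$ as $\aen'$-modules. This gives (\ref{elliptic}), and
(\ref{main}) follows. The claim on the category $\Oc$ is then Theorem
\ref{thm:O}.\qed

\end{document}
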